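\documentclass[a4paper]{amsart}

\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\newtheorem{qn}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\sub}{\subseteq}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Fr}{Fra\"{i}ss\'{e} }

\title{Ultrahomogeneous structures with the same automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
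    A structure is finitely homogeneous if it is countably infinite and ultrahomogeneous in a finite relational language. We solve the reconstruction problem for these structures in the negative: there are infinitely many finitely homogeneous structures with isomorphic automorphism groups, no two of which are bi-interpretable, even with parameters. We also show that every second countable soluble profinite group of finite exponent is the Galois group of a finitely homogeneous structure.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns how much of a structure is remembered by its automorphism group, for the following class of structures.

\begin{defn}
    A structure $M$ is \emph{finitely homogeneous} if it is countably infinite, its language is finite and relational, and it is \emph{ultrahomogeneous}: each isomorphism between two finite substructures is the restriction of an element of $\Aut(M)$.

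    Examples include $(\Q,<)$, the random graph, and the countably infinite ultrahomogeneous hypertournaments constructed in \cite{Sul26}.
\end{defn}

All permutation groups carry the topology of pointwise convergence. A finitely homogeneous structure is $\omega$-categorical, and two countable $\omega$-categorical structures are bi-interpretable exactly when their automorphism groups are isomorphic as topological groups (\cite{AZ86}). For this background, and for \Fr limits, see \cite{Hod93}, \cite{Mac11}.

Our main result says that the abstract group does not determine the structure.

\begin{thm} \label{t: main}
    There are finitely homogeneous structures $N_0, N_1, N_2, \ldots$ such that:
    \begin{enumerate}[label=(\roman*)]
        \item the groups $\Aut(N_i)$ are all isomorphic as abstract groups;
        \item for $i \neq j$, no open subgroup of $\Aut(N_i)$ is isomorphic as a topological group to an open subgroup of $\Aut(N_j)$.
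    \end{enumerate}
    In particular no two of the $N_i$ are bi-interpretable, even after naming finitely many constants in each.
\end{thm}

Subsection \ref{ss: motiv} states the problem that this settles (Question \ref{q: rec}), together with a second result (Theorem \ref{t: galois}) on which the solution rests. Subsection \ref{ss: background} describes the earlier counterexamples on which we build.

\subsection{Motivation} \label{ss: motiv}

\subsubsection{The reconstruction problem}

The problem of recovering a structure from its abstract automorphism group has been studied since the 1980s; see the surveys \cite{Las02} and \cite[Section 5]{Mac11}. For finitely homogeneous structures it reads as follows.

\begin{qn} \label{q: rec}
    Let $M, N$ be finitely homogeneous, and suppose that $\Aut(M) \cong \Aut(N)$ as abstract groups. Must $M$ and $N$ be bi-interpretable?
\end{qn}

The answer is positive if $M$ has the \emph{small index property}, meaning that each subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ is open. This property holds for the pure set (\cite{DNT86}), for $(\Q,<)$ (\cite{Tru89}), for the random graph (\cite{HHLS93}), and for the Henson graphs and digraphs (\cite{Her98}); see also \cite{PS17} for structures with free amalgamation. A different method, due to Rubin (\cite{Rub94}), gives reconstruction results for further structures such as the random tournament. Theorem \ref{t: main} shows that the answer in general is negative, and that it remains negative if we allow parameters, or ask only for finitely many bi-interpretability classes per group.

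\subsubsection{Galois groups}

For a countable $\omega$-categorical structure $M$, let $\Aut(M)^\circ$ be the intersection of the open subgroups of finite index in $\Aut(M)$. The quotient $\Gal(M) = \Aut(M)/\Aut(M)^\circ$ is the \emph{Galois group} of $M$ (see \cite{Las82}). It is the group induced on the imaginaries that are algebraic over the empty set. To prove Theorem \ref{t: main} we need to prescribe this group exactly.

\begin{thm} \label{t: galois}
    Let $P$ be a second countable profinite group of finite exponent which has a soluble open subgroup. Then there are a finitely homogeneous structure $M$, one of whose relations is a linear order, and a continuous surjective homomorphism $\rho : \Aut(M) \to P$ whose kernel has no proper open subgroup of finite index. In particular $\Gal(M) \cong P$.
\end{thm}

We do not know whether any other profinite group is the Galois group of a finitely homogeneous structure. Nor do we know whether the structures in Theorem \ref{t: main} can be chosen with ages defined by finitely many forbidden substructures.

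\subsection{Background: earlier counterexamples} \label{ss: background}

\begin{eg}
    \emph{The Cherlin--Hrushovski structure}. For each $n \geq 1$, take a generic equivalence relation with two classes on the $n$-tuples of distinct elements of a countable set. The result is $\omega$-categorical, has Galois group $\F_2^\N$, and lacks the small index property (see \cite{Las82}). Variants of it realise all second countable profinite groups (\cite{EH90}). These constructions use relations of unbounded arity.
\end{eg}

\begin{eg} \label{e: EH}
    \emph{The Evans--Hewitt structures}. Evans and Hewitt (\cite{EH90}) found two $\omega$-categorical structures whose automorphism groups are isomorphic abstractly but not topologically. Their idea is to use a finite central extension of the Galois group which splits, but does not split continuously. We use the same idea in Section \ref{s: rec}. Bodirsky, Evans, Kompatscher and Pinsker (\cite{BEKP18}) extended the result to endomorphism monoids and polymorphism clones, and obtained $\omega$-categorical examples in a finite relational language. Their passage to a finite language does not preserve ultrahomogeneity.
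\end{eg}

\begin{eg} \label{e: trees}
    \emph{Pairs of trees}. Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'{y} (\cite{BHK26}) recently used two trees with a common set of levels to give a finitely homogeneous structure with no precompact Ramsey expansion. Building on this, Carnevale, Feller, Karl and Pinsker (\cite{CFKP26}) refuted Thomas' conjecture on reducts. Their main tool is a Separation Lemma (\cite[Lemma 3.5]{CFKP26}), of which our Lemma \ref{l: sep} is a signed version valid for every prime.

    The paper \cite{CFKP26} is the closest to the present one. It announces, for a future update, finitely homogeneous structures with infinite Galois group and without the small index property. Such structures also follow from Theorem \ref{t: galois}, and we claim no priority for their existence. An infinite Galois group is not by itself enough for the method of Example \ref{e: EH}. For instance, a continuous central extension of $\F_2^\N$ by a finite group is pulled back from a finite direct factor, so if it splits at all then it splits continuously. One needs a suitable profinite quotient of $\Aut(M)$, and one must also know that $\Aut(M)$ has no further finite quotients over which the extension could split.
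\end{eg}

\subsection{Structure of the paper and proof outline}

Section \ref{s: pairs} develops an idea from Sullivan's construction of continuum-many ultrahomogeneous hypertournaments. In \cite[Proposition 2.5]{Sul26}, two points $b, c$ are amalgamated by choosing an auxiliary linear order on the base and writing it into the relations through the new pair $bc$. Every set containing $b$ and $c$ inherits this pattern, and so cannot be what Sullivan calls pair-cancelling. Thus one pair controls sets of all sizes, and the auxiliary order need not be compatible with any choice made for other pairs. We replace the auxiliary order by a full system of coordinates, and we order the pairs, with new pairs last, so that each set can tell which pair to consult. This shows that a large class of permutation groups, which we call \emph{describable}, are quotients of automorphism groups of finitely homogeneous structures (Proposition \ref{p: pairs}).

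In Section \ref{s: sums}, we obtain arbitrary functions of unboundedly many variables as signed sums of a function of two variables. Section \ref{s: galois} uses this to add one elementary abelian layer at a time to a profinite quotient of a describable group, and deduces Theorem \ref{t: galois}. In Section \ref{s: rec}, we apply that theorem to a group of nilpotency class two with infinitely many central extensions of the Evans--Hewitt kind, and we prove Theorem \ref{t: main}.

We use the open mapping theorem without further comment: a continuous surjective homomorphism between Polish groups is open (\cite[Theorem 2.3.3]{Gao09}).

\medskip

\textbf{LLM disclosure.} This paper, including its proofs, was written by an LLM (Claude).

\section{Amalgamation along the leading pair} \label{s: pairs}

\begin{defn}
    Let $\Omega$ be a non-empty set, finite or countable, and let $H \leq \Sym(\Omega)$. A \emph{description} of $H$ is a structure $D$ with domain $\Omega$, in a finite relational language, such that each isomorphism between finite substructures of $D$ is the restriction of an element of $H$. We call $H$ \emph{describable} if it has a description.
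\end{defn}

We do not require $H$ to preserve $D$, so a description of $H$ also describes every larger group. A describable group has finitely many orbits on $\Omega$. We always assume that one of the relation symbols of $D$ is interpreted as equality.

\begin{notn}
    For a map $f : S \to \Omega$, let $f^*D$ be the structure on $S$ in which $R(\bar{s})$ holds exactly when $D \models R(f(\bar{s}))$. If $S$ is finite and $f^*D = f'^*D$, then $f(s) \mapsto f'(s)$ is a well-defined isomorphism between finite substructures of $D$. Hence, for finite $S$,
    \begin{equation} \label{e: pullback}
        f^*D = f'^*D \quad \Longrightarrow \quad f' = gf \text{ for some } g \in H.
    \end{equation}
\end{notn}

For the rest of this section, fix a closed group $H \leq \Sym(\Omega)$ with a description $D$. Let $\mc{L}$ be the finite language with a binary symbol $<$, a quaternary symbol $\prec$, a unary symbol for each orbit of $H$ on $\Omega$, and an $(n+2)$-ary symbol $R^+$ for each $n$-ary symbol $R$ of $D$.

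\begin{defn} \label{d: admissible}
    Let $A$ be a finite $\mc{L}$-structure in which $<$ is a linear order and $\prec$ encodes a linear order on the two-element subsets. Let $S \sub A$ with $|S| \geq 2$. The \emph{leading pair} of $S$ is its $\prec$-greatest two-element subset $\{u, v\}$, where $u < v$. The \emph{chart} of $S$ is the structure on $S$, in the language of $D$, in which $R(\bar{s})$ holds exactly when $A \models R^+(u, v, \bar{s})$.

    Given $f : A \to \Omega$, we call $(A, f)$ \emph{admissible} if:
    \begin{itemize}
        \item each $a \in A$ satisfies just one unary symbol, namely that of the orbit of $f(a)$;
        \item for each $S \sub A$ with $|S| \geq 2$, there is $g \in H$ such that the chart of $S$ is $(gf|_S)^*D$.
    \end{itemize}
\end{defn}

The chart of $S$ depends only on the substructure induced on $S$, so admissibility passes to substructures.

\begin{lem} \label{l: unique}
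    Let $(A, f)$ be admissible, and let $f' : A \to \Omega$. Then $(A, f')$ is admissible if and only if $f' = gf$ for some $g \in H$.
\end{lem}
\begin{proof}
    Both conditions of Definition \ref{d: admissible} are unchanged on replacing $f$ by $gf$. Conversely, suppose that $(A, f')$ is admissible. If $|A| \leq 1$, use the unary symbols. Otherwise the chart of $A$ equals both $(hf)^*D$ and $(h'f')^*D$ for some $h, h' \in H$, and we apply (\ref{e: pullback}).
\end{proof}

\begin{lem} \label{l: amalg}
    The class of admissible pairs has strong amalgamation.
\end{lem}
\begin{proof}
    Let $(B, f_B)$ and $(C, f_C)$ be admissible and agree on $A = B \cap C$, which may be empty. Put $f = f_B \cup f_C$. Call a two-element subset of $B \cup C$ \emph{new} if it meets both $B \setminus A$ and $C \setminus A$.

    Extend the two orders $<$ to a linear order on $B \cup C$. Extend the two orders $\prec$ to a linear order on the two-element subsets of $B \cup C$ in which the new pairs come last. For each new pair $u < v$, each symbol $R$ of $D$ and each tuple $\bar{s}$ in $B \cup C$, let $R^+(u, v, \bar{s})$ hold exactly when $D \models R(f(\bar{s}))$. Add no other tuples to $R^+$. This does not alter $B$ or $C$.

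    Let $S \sub B \cup C$ with $|S| \geq 2$. If $S$ lies in $B$ or in $C$, its chart is as required. Otherwise $S$ contains a new pair. Its leading pair is then new, so its chart is $(f|_S)^*D$.
\end{proof}

\begin{prop} \label{p: pairs}
    There are a finitely homogeneous $\mc{L}$-structure $M$, linearly ordered by $<$, and a surjection $f : M \to \Omega$ with the following properties.
    \begin{enumerate}[label=(\roman*)]
        \item \label{i: lift} Let $\alpha$ be an isomorphism between finite substructures of $M$, and let $g \in H$ satisfy $f\alpha = gf$ on the domain of $\alpha$. Then $\alpha$ extends to some $\sigma \in \Aut(M)$ with $f\sigma = gf$.
        \item \label{i: pi} The equation $f\sigma = \pi(\sigma)f$ defines a continuous open surjective homomorphism $\pi : \Aut(M) \to H$.
        \item \label{i: kernel} Every continuous homomorphism from $\ker \pi$ to a finite group is trivial.
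    \end{enumerate}
\end{prop}
\begin{proof}
    Regard a map to $\Omega$ as a family of unary relations indexed by $\Omega$. There are countably many admissible pairs up to isomorphism, so by Lemma \ref{l: amalg} they have a \Fr limit $(M, f)$. The set $M$ is infinite and $f$ is onto.

    \ref{i: lift}: The structure $(M, gf)$ is ultrahomogeneous, and by Lemma \ref{l: unique} it has the same age as $(M, f)$. The map $\alpha$ is a finite partial isomorphism from $(M, gf)$ to $(M, f)$. By back-and-forth it extends to an isomorphism $\sigma$, which is as required.

    If $\alpha : A \to A'$ is any isomorphism between finite substructures of $M$, then $(A, f\alpha)$ is admissible, so by Lemma \ref{l: unique} a suitable $g$ exists. Thus the $\mc{L}$-structure $M$ is ultrahomogeneous.

    \ref{i: pi}: Let $\sigma \in \Aut(M)$. We have just seen that on each finite subset of $M$ we have $f\sigma = gf$ for some $g \in H$. So $f(a) \mapsto f(\sigma a)$ is a well-defined permutation $\pi(\sigma)$ of $\Omega$, and it lies in $H$ because $H$ is closed. Clearly $\pi$ is a homomorphism. For each finite $A \sub M$, part \ref{i: lift} with $\alpha = \mathrm{id}_A$ shows that $\pi$ maps the pointwise stabiliser of $A$ onto the pointwise stabiliser of $f(A)$ in $H$. Hence $\pi$ is continuous, open and (taking $A$ empty) surjective.

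    \ref{i: kernel}: Let $K = \ker \pi = \Aut(M, f)$, and let $\theta$ be a continuous homomorphism from $K$ to a finite group. Then $\theta$ kills the stabiliser $K_{\bar{a}}$ of some finite tuple $\bar{a}$. Hence it kills $K_{\bar{c}}$ for every $\bar{c}$ in the orbit $O = K\bar{a}$, and we may colour $O$ by giving $\tau\bar{a}$ the colour $\theta(\tau)$. It suffices to show that this colouring is constant. By strong amalgamation, any two tuples in $O$ are disjoint from a third, so we need only compare disjoint $\bar{b}, \bar{b}' \in O$.

    Let $B$ be the substructure of $(M, f)$ on $\bar{b}\bar{b}'$, and let $C$ be a disjoint copy of the substructure on $\bar{a}$, enumerated correspondingly by $\bar{c}$. Amalgamate $B$ and $C$ over the empty set as in Lemma \ref{l: amalg}. In doing so, put $B < C$, put the pairs in $B$ before the pairs in $C$, and order the new pairs lexicographically. Then $\bar{b}\bar{c} \mapsto \bar{b}'\bar{c}$ is a partial isomorphism of the amalgam, since $\bar{b} \mapsto \bar{b}'$ is an isomorphism preserving $f$. Embed the amalgam in $(M, f)$ over $B$. Now $\bar{c} \in O$, and some element of $K_{\bar{c}}$ sends $\bar{b}$ to $\bar{b}'$. So $\bar{b}$ and $\bar{b}'$ have the same colour.
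\end{proof}

\section{Inducing functions from sums over boxes} \label{s: sums}

Fix a prime $p$ and a countable linear order $\Lambda$. The constructions in this section are adapted from \cite[Sections 2 and 3]{CFKP26}, which treat the case $p = 2$. We give full proofs, as we need signs for odd $p$.

\begin{defn}
    Let $X(\Lambda)$ be the set of finitely supported functions $\Lambda \to \F_p$. For distinct $x, x' \in X(\Lambda)$, let $\delta(x, x')$ be the least $\ell \in \Lambda$ with $x(\ell) \neq x'(\ell)$, and let $\lambda(x, x') = x(\ell) - x'(\ell)$ for this $\ell$. We call $(\delta(x,x'), \lambda(x,x'))$ the \emph{initial term} of $x - x'$. Put $\lambda(x, x) = 0$.

    An \emph{isometry} is an injection from a subset of $X(\Lambda)$ to $X(\Lambda)$ which preserves $\delta$ and $\lambda$. Let $I(\Lambda)$ be the group of bijective isometries $X(\Lambda) \to X(\Lambda)$.
\end{defn}

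\begin{lem} \label{l: isom}
    Each isometry with finite domain extends to an element of $I(\Lambda)$.
\end{lem}
\begin{proof}
    By back-and-forth, it suffices to extend an isometry $\varphi$ with finite non-empty domain $A$ to one further point $x$. Choose $a \in A$ with $\ell = \delta(x, a)$ as large as possible, and obtain $\varphi(x)$ from $\varphi(a)$ by adding $\lambda(x, a)$ in coordinate $\ell$. For $b \in A \setminus \{a\}$, compare
    \[x - b = (x - a) + (a - b) \quad \text{and} \quad \varphi(x) - \varphi(b) = (\varphi(x) - \varphi(a)) + (\varphi(a) - \varphi(b)).\]
    Corresponding summands have equal initial terms. The two initial terms do not cancel, since otherwise $\delta(x, b) > \ell$. So the two sums have equal initial terms.
\end{proof}

\begin{defn}
    Let $S \sub \Lambda$ be finite. Identify $\{0, 1\}^S$ with a subset of $X(\Lambda)$ by extending functions by zero. An \emph{$S$-cube} is an isometry $c : \{0, 1\}^S \to X(\Lambda)$; the inclusion map is an example. For $k : X(\Lambda) \to \F_p$, define
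    \[\Delta_c(k) = \sum_{\varepsilon \in \{0,1\}^S} (-1)^{|S| - |\varepsilon|}\, k(c(\varepsilon)),\]
    where $|\varepsilon|$ is the number of ones in $\varepsilon$. For finite $R \sub \Lambda$, put $m_R(x) = \prod_{\ell \in R} x(\ell)$.
\end{defn}

\begin{lem} \label{l: cube}
    Let $c$ be an $S$-cube. Then $\Delta_c(m_S) = 1$. If $R \neq S$ and $\max(R \sd S) \in S$, then $\Delta_c(m_R) = 0$.
\end{lem}
\begin{proof}
    If $\varepsilon, \varepsilon'$ agree below $\ell$, then $c(\varepsilon)(\ell) - c(\varepsilon')(\ell) = \varepsilon(\ell) - \varepsilon'(\ell)$, as $c$ is an isometry. So the factor $c(\varepsilon)(\ell)$ of $m_R(c(\varepsilon))$ is $\varepsilon(\ell)$ plus a function of the coordinates of $\varepsilon$ below $\ell$.

    If $R = S$, let $t_1 > \cdots > t_j$ list $S$. Otherwise let $s = \max(R \sd S)$, and let $t_1 > \cdots > t_j$ list the elements of $S$ above $s$; these are also the elements of $R$ above $s$. Carry out the signed summations over $\varepsilon(t_1), \ldots, \varepsilon(t_j)$ in this order. At step $i$, the only remaining factor involving $\varepsilon(t_i)$ is $c(\varepsilon)(t_i)$, and the summation replaces this factor by $1$. If $R = S$, the result is $1$. Otherwise all remaining factors are indexed by elements below $s$, so the signed summation over $\varepsilon(s)$ gives $0$.
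\end{proof}

To deal with the case $\max(R \sd S) \in R$ we use a second order, in which the comparison is reversed.

\begin{defn}
    Let $\Lambda' = (\Lambda \cup \{+\infty\}) \times (\Lambda \cup \{-\infty\})$, where $(a, b) < (a', b')$ if $a < a'$, or if $a = a'$ and $b > b'$. For $S = \{s_1 > \cdots > s_d\} \sub \Lambda$, put $s_0 = +\infty$, $s_{d+1} = -\infty$ and
    \[S' = \{(s_i, s_{i+1}) \mid 0 \leq i \leq d\} \sub \Lambda'.\]
    Let $Z = X(\Lambda) \times X(\Lambda')$. An \emph{$S$-box} is a pair $\beta = (c, c')$, where $c$ is an $S$-cube in $X(\Lambda)$ and $c'$ is an $S'$-cube in $X(\Lambda')$. For $k : Z \to \F_p$, let $\Delta_\beta(k)$ be the result of applying $\Delta_c$ in the first variable and $\Delta_{c'}$ in the second.
\end{defn}

\begin{lem} \label{l: sep}
    For every function $\phi$ from the finite subsets of $\Lambda$ to $\F_p$, there is $k : Z \to \F_p$ such that $\Delta_\beta(k) = \phi(S)$ for all finite $S \sub \Lambda$ and all $S$-boxes $\beta$.
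\end{lem}
\begin{proof}
    Put $\mu_R(x, y) = m_R(x) m_{R'}(y)$. Let $\beta = (c, c')$ be an $S$-box, so that $\Delta_\beta(\mu_R) = \Delta_c(m_R) \Delta_{c'}(m_{R'})$. By Lemma \ref{l: cube}, this is $1$ if $R = S$, and it is $0$ if $R \neq S$ and $\max(R \sd S) \in S$.

    Suppose that $R \neq S$ and $r = \max(R \sd S) \in R$. Let $a$ be the least element of $S \cup \{+\infty\}$ above $r$. The sets $R'$ and $S'$ have the same elements with first coordinate greater than $a$. Each has exactly one element with first coordinate $a$: this is $(a, r)$ for $R'$, and $(a, s)$ with $s < r$ for $S'$. Thus $\max(R' \sd S') = (a, s) \in S'$, and Lemma \ref{l: cube} for $\Lambda'$ gives $\Delta_\beta(\mu_R) = 0$ again.

    Now let $k = \sum_R \phi(R) \mu_R$. At each point $(x, y)$ only finitely many terms are non-zero, since $\mu_R(x, y) \neq 0$ forces $R$ to lie in the support of $x$. As $\Delta_\beta$ involves finitely many points, we may apply it term by term.
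\end{proof}

\section{Prescribing the Galois group} \label{s: galois}

\begin{defn}
    A profinite group $P$ is \emph{attained} if there are a group $H \leq \Sym(\Omega)$, with $\Omega$ finite or countable, and a continuous surjective homomorphism $\rho : H \to P$ whose kernel is describable.
\end{defn}

Each finite group is attained by its regular action, since naming all points describes the trivial group. A closed subgroup of an attained group is attained: take its preimage under $\rho$.

\begin{lem} \label{l: ordered}
    If $P$ is attained, then it is attained by a closed group of permutations of a countably infinite set which preserves a linear order.
\end{lem}
\begin{proof}
    Let $\rho : H \to P$ witness that $P$ is attained. For each open normal $U \leq P$, the coset $\rho(h)U$ depends only on the restriction of $h$ to some fixed finite set. So $\rho$ extends to a continuous homomorphism on the closure of $H$, and we may assume that $H$ is closed.

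    Let $D$ be a description of $\ker \rho$, and hence of $H$. Take $M, f, \pi$ from Proposition \ref{p: pairs}. We claim that the expansion of $M$ by the relations of $f^*D$ describes the kernel of $\rho\pi : \Aut(M) \to P$. If $\alpha$ is a finite partial isomorphism of this expansion, then (\ref{e: pullback}), applied to $\ker \rho$, gives $g \in \ker \rho$ with $f\alpha = gf$ on the domain of $\alpha$. By Proposition \ref{p: pairs}\ref{i: lift}, the map $\alpha$ extends to an automorphism $\sigma$ with $\pi(\sigma) = g$, as required.
\end{proof}

\subsection{Adding an abelian layer}

If $U$ is an open normal subgroup of a profinite group $Q$, then $Q$ acts on $\F_p^{Q/U}$ by $(q \cdot a)(\xi) = a(q^{-1}\xi)$.

\begin{lem} \label{l: wreath}
    Let $Q$ be attained, let $p$ be prime, and let $U_0, U_1, \ldots$ be open normal subgroups of $Q$. Then the profinite group $W = \big(\prod_n \F_p^{Q/U_n}\big) \rtimes Q$ is attained.
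\end{lem}
\begin{proof}
    By Lemma \ref{l: ordered}, the group $Q$ is attained by some $\rho : H \to Q$, where $H$ is a group of automorphisms of a countably infinite linear order $\Lambda$. Let $H_0 = \ker \rho$. We use the notation of Section \ref{s: sums}.

    Choose finite sets $S_n \sub \Lambda$, of pairwise distinct sizes, such that $\rho$ maps the pointwise stabiliser of $S_n$ into $U_n$. As $H$ preserves the order, this is also the setwise stabiliser. So $\gamma_n(hS_n) = \rho(h)U_n$ defines an equivariant surjection $\gamma_n$ from the orbit $O_n$ of $S_n$ onto $Q/U_n$. The orbits $O_n$ are pairwise disjoint.

    Let $K$ be the additive group of functions $k : Z \to \F_p$ for which there is $a = (a_n) \in \prod_n \F_p^{Q/U_n}$ with
    \[\Delta_\beta(k) = a_n(\gamma_n(S)) \quad \text{for all } n, \text{ all } S \in O_n \text{ and all $S$-boxes } \beta.\]
    The element $a = a(k)$ is unique, and each $a_n(k)$ is determined by the values of $k$ on a finite set depending only on $n$. The map $k \mapsto a(k)$ is additive, and it is surjective by Lemma \ref{l: sep}.

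    The group $H$ acts on $\Lambda'$ coordinatewise, fixing $\pm\infty$. It therefore acts on $X(\Lambda)$ and $X(\Lambda')$ by permuting coordinates, and it normalises $I(\Lambda)$ and $I(\Lambda')$. So $G = (I(\Lambda) \times I(\Lambda')) \rtimes H$ acts on $Z$. Write $\bar{g}$ for the image of $g \in G$ in $H$. If $g = (i, i')h$ and $(c, c')$ is an $S$-box, then $(ihch^{-1}, i'hc'h^{-1})$ is an $hS$-box, and corresponding points carry the same signs. Hence $K$ is invariant under the action $(g \cdot k)(z) = k(g^{-1}z)$, and
    \begin{equation} \label{e: equivariant}
        a(g \cdot k) = \rho(\bar{g}) \cdot a(k).
    \end{equation}

    The group $H^+ = K \rtimes G$ acts faithfully on the countable set $\Omega^+ = \Lambda \sqcup (Z \times \F_p)$ by
    \[(k, g)\ell = \bar{g}\ell, \qquad (k, g)(z, t) = (gz,\ t + k(gz)).\]
    By (\ref{e: equivariant}), the map $\rho^+(k, g) = (a(k), \rho(\bar{g}))$ is a surjective homomorphism $H^+ \to W$. It is continuous, because $\rho$ is continuous and $k(z) = 0$ whenever $(k, g)$ fixes $(z, 0)$. Its kernel contains $G_0 = (I(\Lambda) \times I(\Lambda')) \rtimes H_0$, so it remains to find a description of $G_0$ on $\Omega^+$.

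    Let $D$ be a description of $H_0$. Define partial maps $\nu_0, \ldots, \nu_3$ from $(\Omega^+)^2$ to $\Lambda \cup \{\pm\infty\}$ as follows. If $w \in \Lambda$, let $\nu_0(w, w') = w$. If $w = (x, y, t)$ and $w' = (x', y', t')$, let
    \[\nu_1(w, w') = \delta(x, x') \text{ when } x \neq x', \qquad (\nu_2(w, w'), \nu_3(w, w')) = \delta(y, y') \text{ when } y \neq y'.\]
    Equip $\Omega^+$ with the following finitely many relations:
    \begin{itemize}
        \item unary relations for membership of $\Lambda$ and for each value of $t$;
        \item binary relations for each value of $\lambda(x, x')$, for each value of $\lambda(y, y')$, for $\nu_2 = +\infty$ and for $\nu_3 = -\infty$;
        \item for each $n$-ary symbol $R$ of $D$ and all $i_1, \ldots, i_n \leq 3$, the $2n$-ary relation stating that $\nu_{i_1}(w_1, w_1'), \ldots, \nu_{i_n}(w_n, w_n')$ are defined, lie in $\Lambda$ and satisfy $R$.
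    \end{itemize}
    Let $\alpha$ be a finite partial isomorphism of this structure. The assignment $\nu_i(w, w') \mapsto \nu_i(\alpha w, \alpha w')$, restricted to values in $\Lambda$, is an isomorphism between finite substructures of $D$. So it extends to some $h \in H_0$. The map $h^{-1}\alpha$ fixes the points of $\Lambda$ in its domain, preserves the coordinate $t$, and acts on the coordinates $x$ and $y$ by isometries with finite domain. By Lemma \ref{l: isom} it extends to an element of $I(\Lambda) \times I(\Lambda')$. Thus $\alpha$ extends to an element of $G_0$.
\end{proof}

\begin{lem} \label{l: extension}
    Let $P$ be a second countable profinite group, and let $A$ be a closed normal subgroup which is an elementary abelian $p$-group. If $Q = P/A$ is attained, then so is $P$.
\end{lem}
\begin{proof}
    We use the embedding of Krasner and Kaloujnine (\cite{KK51}). List the continuous homomorphisms $A \to \F_p$ as $\chi_0, \chi_1, \ldots$, allowing repetitions; they separate the points of $A$. For each $n$, choose an open normal $T_n \leq P$ such that $\chi_n$ vanishes on $A \cap T_n$. Extend $\chi_n$ to a homomorphism on $V_n = AT_n$ which vanishes on $T_n$. Put $U_n = V_n/A$, and identify $Q/U_n$ with $P/V_n$.

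    Choose coset representatives $t_n : P/V_n \to P$ with $t_n(V_n) = 1$. For $x \in P$, define $a^x_n \in \F_p^{Q/U_n}$ by
    \[a^x_n(\xi) = \chi_n\big(t_n(\xi)^{-1}\, x\, t_n(x^{-1}\xi)\big).\]
    Then $a^{xy}_n(\xi) = a^x_n(\xi) + a^y_n(x^{-1}\xi)$. So $x \mapsto ((a^x_n)_n, xA)$ is a continuous homomorphism from $P$ to the group $W$ of Lemma \ref{l: wreath}. It is injective, as $a^x_n(V_n) = \chi_n(x)$ for $x \in A$. By compactness, $P$ is isomorphic to a closed subgroup of $W$.
\end{proof}

\subsection{Removing the other finite quotients}

\begin{proof}[Proof of Theorem \ref{t: galois}]
    The normal core of a soluble open subgroup of $P$ is open and soluble. Take its closed derived series, and refine each abelian factor by repeatedly passing to $p$-th powers for primes $p$ dividing the exponent. This gives a finite chain of closed normal subgroups of $P$ in which the top factor is finite and the other factors are elementary abelian. By Lemma \ref{l: extension} and induction, $P$ is attained. By Lemma \ref{l: ordered}, it is attained by some $\rho_1 : H \to P$ with $H \leq \Sym(\Omega)$ closed. Let $H_0 = \ker \rho_1$, with description $D$.

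    Let $H'$ be the group of permutations of $\Omega \times \N$ of the form $(w, j) \mapsto (h_j w, \tau j)$, where $\tau \in \Sym(\N)$, each $h_j$ lies in $H$, and $\rho_1(h_j)$ does not depend on $j$. Then $H'$ is closed, and the common value of the $\rho_1(h_j)$ defines a continuous surjective homomorphism $\rho' : H' \to P$. Its kernel is the full wreath product $H_0 \wr \Sym(\N)$. This is described by the disjoint union of countably many copies of $D$, together with the equivalence relation whose classes are the copies.

    An open normal subgroup of $H_0 \wr \Sym(\N)$ contains the pointwise stabiliser of $\Omega \times \{0, \ldots, n\}$ for some $n$. By normality it contains each factor $H_0$ and each transposition in $\Sym(\N)$. These generate a dense subgroup, so $\ker \rho'$ has no proper open normal subgroup.

    Apply Proposition \ref{p: pairs} to $H'$, obtaining $M$ and $\pi : \Aut(M) \to H'$, and let $\rho = \rho'\pi$. A continuous homomorphism from $\ker \rho$ to a finite group kills $\ker \pi$, by part \ref{i: kernel}. As $\pi$ is open, it therefore factors continuously through $\ker \rho'$, and so is trivial. Hence $\ker \rho$ has no proper open subgroup of finite index, and so $\ker \rho \leq \Aut(M)^\circ$. The reverse inclusion holds because $P$ is profinite.
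\end{proof}

\section{Infinitely many topologies on one group} \label{s: rec}

\subsection{Central extensions which split only abstractly}

\begin{defn}
    Let $\Gamma = \F_2^\N \times \F_2^{\N \times \N}$, with the product topology and the multiplication
    \[(a, b)(a', b') = (a + a',\ b + b' + a \otimes a'), \quad \text{where } (a \otimes a')_{ij} = a_i a'_j.\]
    This is a second countable profinite group of nilpotency class two and exponent four. Write $e_i$ for the standard unit vectors of $\F_2^\N$, and let $z$ be the central involution
    \[z = \Big(0,\ \sum_{i \in \N} (e_{2i} \otimes e_{2i+1} + e_{2i+1} \otimes e_{2i})\Big).\]
    Let $Q = (\Gamma / \langle z \rangle)^\N$. For $n \geq 1$, let $P_n$ be the quotient of $\Gamma^\N$ by the closed central subgroup
    \[\{(z^{\epsilon_i})_{i \in \N} \mid \epsilon \in \F_2^\N,\ \epsilon_0 + \cdots + \epsilon_{n-1} = 0\}.\]
    The natural map $\kappa_n : P_n \to Q$ has a central kernel of order two, which we write as $\{1, z_n\}$.
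\end{defn}

\begin{lem} \label{l: Pn}
    Let $n \geq 1$.
    \begin{enumerate}[label=(\roman*)]
        \item \label{i: abstract} There is an abstract homomorphism $\chi_n : P_n \to \F_2$ with $\chi_n(z_n) = 1$.
        \item \label{i: continuous} If $\theta$ is a continuous homomorphism from $P_n$ to a finite group $E$ which does not kill $z_n$, then $|E| \geq 2^n$.
    \end{enumerate}
\end{lem}
\begin{proof}
    \ref{i: abstract}: We have $(a, b)^2 = (0, a \otimes a)$. So each element of the abstract subgroup $\Gamma^2$ generated by the squares has the form $(0, b)$, with $b$ a matrix of finite rank. The matrix defining $z$ has infinite rank, so $z$ is non-zero in the $\F_2$-vector space $\Gamma/\Gamma^2$. Choose a homomorphism $\chi : \Gamma \to \F_2$ with $\chi(z) = 1$. Then $(u_i)_i \mapsto \sum_{i < n} \chi(u_i)$ descends to the required map on $P_n$.

    \ref{i: continuous}: The commutator of $(a, b)$ and $(a', b')$ is $(0, a \otimes a' + a' \otimes a)$, so $z$ lies in the closure of the derived subgroup of $\Gamma$. For $i < n$, let $E_i \leq E$ be the image of the $i$-th factor of $\Gamma^\N$. The copy of $z$ in this factor maps to $\theta(z_n) \neq 1$, so $E_i$ is non-abelian. As $E_i$ centralises $E_0 \cdots E_{i-1}$, it is not contained in this subgroup. So $1 < E_0 < E_0E_1 < \cdots < E_0 \cdots E_{n-1}$ is a strictly increasing chain of subgroups.
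\end{proof}

Apply Theorem \ref{t: galois} to $Q$, obtaining a linearly ordered finitely homogeneous structure $M$ and a map $\rho : \Aut(M) \to Q$. Put $G = \Aut(M)$, and define Polish groups
\[G_n = \{(\sigma, x) \in G \times P_n \mid \rho(\sigma) = \kappa_n(x)\}.\]
Both projections from $G_n$ are surjective. The kernel of $G_n \to G$ is generated by the central involution $\zeta = (1, z_n)$. Let $d(n)$ be the least order of a finite group admitting a continuous homomorphism from $G_n$ which does not kill $\zeta$. As $P_n$ is profinite, $d(n)$ is finite.

\begin{lem} \label{l: Gn}
    For each $n \geq 1$, we have $G_n \cong G \times \F_2$ as abstract groups, and $d(n) \geq 2^n$.
\end{lem}
\begin{proof}
    By Lemma \ref{l: Pn}\ref{i: abstract}, the map $(\sigma, x) \mapsto (\sigma, \chi_n(x))$ is an isomorphism. The kernel of the open map $G_n \to P_n$ is $\ker \rho \times \{1\}$, which has no proper open subgroup of finite index. So each continuous homomorphism from $G_n$ to a finite group factors continuously through $P_n$, and Lemma \ref{l: Pn}\ref{i: continuous} applies.
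\end{proof}

\subsection{Realising the extensions}

\begin{lem} \label{l: Mn}
    For each $n \geq 1$, there is a finitely homogeneous structure $M_n$, with domain of the form $M \sqcup Y$, such that $\Aut(M_n) \cong G_n$ as topological groups. Under this isomorphism, $G_n$ acts on $M$ through $G$, and $\zeta$ moves every point of $Y$.
\end{lem}
\begin{proof}
    Choose an open normal $V \leq P_n$ with $z_n \notin V$. Choose a non-empty finite tuple $\bar{a}$ in $M$ with $\rho(G_{\bar{a}}) \leq \kappa_n(V)$. Let $Y$ be the orbit of $(\bar{a}, V)$ under the coordinatewise action of $G_n$ on $G\bar{a} \times P_n/V$. If $(\sigma, x) \in G_n$ and $\sigma\bar{a} = \bar{a}$, then $x \in V \cup z_nV$. So each fibre of the projection $Y \to G\bar{a}$ has two points, and $\zeta$ swaps them. In particular $G_n$ acts faithfully and continuously on $M \sqcup Y$, with finitely many orbits on tuples of each length. We will use the following observation:
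    \begin{equation} \label{e: rigid}
        \text{if } w, w' \in Y, \text{ then no element of } G_n \text{ sends } (w, w') \text{ to } (w, \zeta w').
    \end{equation}
    Indeed, if $(\sigma, x)$ fixes $w$, then $x \in V$, and so $x$ fixes the second coordinate of $w'$.

    Let $r \geq 2$ bound the arities in the language of $M$. Let $M_n$ be the structure on $M \sqcup Y$ with one relation for each $G_n$-orbit of tuples of length at most $r$. Each point $w$ of $M_n$ has an underlying tuple in $M$: this is $w$ itself if $w \in M$, and its first coordinate if $w \in Y$.

    Let $\alpha$ be an isomorphism between finite substructures of $M_n$. On any $r$ points, it agrees with an element of $G_n$. So matching the entries of the underlying tuples of $w$ and $\alpha w$, for all $w$ in the domain of $\alpha$, gives a well-defined finite partial isomorphism of $M$. Extend this to an element of $G$, and lift it to $g \in G_n$. Then $g^{-1}\alpha$ fixes the points of $M$ in its domain, and sends each point $w$ of $Y$ in its domain to $w$ or $\zeta w$. By (\ref{e: rigid}), the same alternative holds for all such $w$. So $\alpha$ is a restriction of $g$ or of $g\zeta$, and $M_n$ is ultrahomogeneous.

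    Finally, let $\beta \in \Aut(M_n)$. Then $\beta|_M \in G$; lift this to $g \in G_n$. The automorphism $g^{-1}\beta$ fixes $M$ pointwise, and hence preserves each fibre of $Y \to G\bar{a}$. By (\ref{e: rigid}) it is $1$ or $\zeta$. So $G_n \to \Aut(M_n)$ is a continuous bijective homomorphism of Polish groups, and hence a homeomorphism.
\end{proof}

Any two of the groups $G_n$ have isomorphic open subgroups. To obtain examples which differ even after naming constants, we take infinitely many copies.

\begin{defn}
    Let $M_n^\infty$ be the disjoint union of copies of $M_n$ indexed by $\N$, which we call \emph{blocks}, together with the equivalence relation of lying in the same block. This structure is finitely homogeneous, and its automorphism group is the full wreath product $W_n = G_n \wr \Sym(\N)$. Write $G_n^{(j)}$ for the copy of $G_n$ supported on block $j$, and $\zeta_j$ for the copy of $\zeta$ in it.
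\end{defn}

\begin{lem} \label{l: centraliser}
    If $t \in W_n$ has an open centraliser, then $t \in \prod_j \langle \zeta_j \rangle$.
\end{lem}
\begin{proof}
    Fix $j$. The element $t$ commutes with an open subgroup $C$ of $G_n^{(j)}$. The support of $C$ is a non-empty $t$-invariant subset of block $j$, so $t$ preserves this block. Let $a$ lie in the copy of $M$ in this block. The stabiliser $C_a$ fixes $t^i a$ for all $i$. Being open in $G_n^{(j)}$, it has finitely many orbits on the block, so the $t$-cycle of $a$ is finite. As $t$ preserves the linear order of $M$, we have $ta = a$. So $t$ acts on block $j$ as $1$ or $\zeta_j$.
\end{proof}

\begin{prop} \label{p: local}
    If some open subgroups $O \leq W_n$ and $O' \leq W_m$ are isomorphic as topological groups, then $d(n) = d(m)$.
\end{prop}
\begin{proof}
    By symmetry, it suffices to show that $d(n) \leq d(m)$. After shrinking $O$, and $O'$ correspondingly, we may assume that $O$ is the pointwise stabiliser of a finite set $A$ which contains a point of $Y$ in each block that it meets.

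    As $O'$ is open, it contains $G_m^{(j)}$ for some $j$. Let $t'$ be the element $\zeta_j$ of this factor. The centraliser of $t'$ in $O'$ is the open subgroup of elements preserving block $j$. Restriction to that block maps this centraliser continuously to $G_m$, and sends $t'$ to $\zeta$. So the centraliser has a continuous homomorphism to a group of order $d(m)$ which does not kill $t'$.

    Transferring this to $O$, we obtain $t \in O$ with open centraliser $C \leq O$, and a continuous homomorphism $\theta$ from $C$ to a group of order $d(m)$ with $\theta(t) \neq 1$. By Lemma \ref{l: centraliser}, we have $t = \prod_{j \in J} \zeta_j$ for some $J \sub \N$. As $t$ fixes $A$, no block indexed by $J$ meets $A$. Hence $G_n^{(j)} \leq C$ for all $j \in J$. The finite partial products of $\prod_{j \in J} \zeta_j$ converge to $t$, so $\theta(\zeta_j) \neq 1$ for some $j \in J$. Restricting $\theta$ to $G_n^{(j)}$ gives $d(n) \leq d(m)$.
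\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{t: main}]
    By Lemma \ref{l: Gn}, the numbers $d(n)$ are unbounded. Choose $n_0, n_1, \ldots$ such that the $d(n_i)$ are pairwise distinct, and let $N_i = M_{n_i}^\infty$. Each $N_i$ is finitely homogeneous. By Lemmas \ref{l: Gn} and \ref{l: Mn}, each $\Aut(N_i)$ is isomorphic as an abstract group to $(G \times \F_2) \wr \Sym(\N)$, which proves (i). Part (ii) follows from Proposition \ref{p: local}. Naming finitely many constants replaces an automorphism group by an open subgroup, and a bi-interpretation induces an isomorphism of topological groups, so the last assertion follows from (ii).
\end{proof}

\begin{thebibliography}{HHLS93}

\bibitem[AZ86]{AZ86} G.~Ahlbrandt and M.~Ziegler, Quasi finitely axiomatizable totally categorical theories, \emph{Ann. Pure Appl. Logic} 30 (1986), 63--82.

\bibitem[BEKP18]{BEKP18} M.~Bodirsky, D.~Evans, M.~Kompatscher and M.~Pinsker, A counterexample to the reconstruction of $\omega$-categorical structures from their endomorphism monoid, \emph{Israel J. Math.} 224 (2018), 57--82.

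\bibitem[BHK26]{BHK26} M.~Bodirsky, J.~Hubi\v{c}ka and M.~Kone\v{c}n\'{y}, A counterexample to the Ramsey expansion conjecture, arXiv:2612.28215.

\bibitem[CFKP26]{CFKP26} R.~Carnevale, R.~Feller, L.~Karl and M.~Pinsker, Encodings into finitely homogeneous structures: Thomas' conjecture, arXiv:2612.46848.

\bibitem[DNT86]{DNT86} J.~D.~Dixon, P.~M.~Neumann and S.~Thomas, Subgroups of small index in infinite symmetric groups, \emph{Bull. London Math. Soc.} 18 (1986), 580--586.

\bibitem[EH90]{EH90} D.~M.~Evans and P.~R.~Hewitt, Counterexamples to a conjecture on relative categoricity, \emph{Ann. Pure Appl. Logic} 46 (1990), 201--209.

\bibitem[Gao09]{Gao09} S.~Gao, \emph{Invariant Descriptive Set Theory}, CRC Press, 2009.

\bibitem[Her98]{Her98} B.~Herwig, Extending partial isomorphisms for the small index property of many $\omega$-categorical structures, \emph{Israel J. Math.} 107 (1998), 93--123.

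\bibitem[HHLS93]{HHLS93} W.~Hodges, I.~Hodkinson, D.~Lascar and S.~Shelah, The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph, \emph{J. London Math. Soc.} 48 (1993), 204--218.

\bibitem[Hod93]{Hod93} W.~Hodges, \emph{Model Theory}, Cambridge University Press, 1993.

\bibitem[KK51]{KK51} M.~Krasner and L.~Kaloujnine, Produit complet des groupes de permutations et probl\`{e}me d'extension de groupes III, \emph{Acta Sci. Math. (Szeged)} 14 (1951), 69--82.

\bibitem[Las82]{Las82} D.~Lascar, On the category of models of a complete theory, \emph{J. Symbolic Logic} 47 (1982), 249--266.

\bibitem[Las02]{Las02} D.~Lascar, Automorphism groups of saturated structures; a review, in \emph{Proceedings of the International Congress of Mathematicians} (Beijing, 2002); arXiv:math/0304205.

\bibitem[Mac11]{Mac11} D.~Macpherson, A survey of homogeneous structures, \emph{Discrete Math.} 311 (2011), 1599--1634.

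\bibitem[PS17]{PS17} G.~Paolini and S.~Shelah, The strong small index property for free homogeneous structures, arXiv:1703.10517.

\bibitem[Rub94]{Rub94} M.~Rubin, On the reconstruction of $\aleph_0$-categorical structures from their automorphism groups, \emph{Proc. London Math. Soc.} 69 (1994), 225--249.

\bibitem[Sul26]{Sul26} R.~Sullivan, Ultrahomogeneous hypertournaments, arXiv preprint, November 2026.

\bibitem[Tru89]{Tru89} J.~K.~Truss, Infinite permutation groups II: subgroups of small index, \emph{J. Algebra} 120 (1989), 494--515.

\end{thebibliography}

\end{document}
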